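\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\Ds}{\mathcal D^{s,p}(\mathbb R^N)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tail}{Tail}
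\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\title[The critical fractional $p$-Laplace equation]{Harnack inequality and finite energy of positive solutions to the critical fractional $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study nonnegative weak solutions of $(-\Delta_p)^su=u^{p_s^*-1}$, where $N\ge2$, $s\in(0,1)$, $ps<N$, and either $1<p\le 2$ or $ps\ge p-1$. We prove that every solution in a ball $B_{4R}$ satisfies
\[
\Big(\sup_{B_R}u\Big)\Big(\inf_{B_R}u\Big)^{p-1}\le CR^{-(N-ps)}
\qquad\text{and}\qquad \int_{B_R}u^{p_s^*}\le C,
\]
where $C$ depends only on $N$, $s$ and $p$. Consequently every positive entire solution, with no assumption on its energy, decay or boundedness, has finite energy, is radially symmetric, and obeys sharp two-sided bounds with a universal constant. The entire solutions form a compact set modulo translations and dilations. The proof rests on a Modica-type inequality for the Pohozaev flux and on a positive mass theorem for the fractional $p$-Laplacian.
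\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the critical equation
\begin{equation}\label{eq}
(-\Delta_p)^su=u^{p_s^*-1}\quad\text{in }\Omega,\qquad u\ge0\quad\text{in }\RN,
\end{equation}
where $\Omega\subset\RN$ is open, $N\ge2$, $s\in(0,1)$, $1<p<N/s$ and $p_s^*=\frac{Np}{N-ps}$. With $J(t)=|t|^{p-2}t$, the operator is defined by
\[
\langle(-\Delta_p)^su,\varphi\rangle=\iint\frac{J(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{N+ps}}\,dx\,dy .
\]
A \emph{solution} is a function $u\in W^{s,p}_{\rm loc}(\Omega)$ with $\int_{\RN} u^{p-1}(1+|x|)^{-N-ps}dx<\infty$ that satisfies \eqref{eq} against test functions in $C_c^\infty(\Omega)$. It is \emph{entire} if $\Omega=\RN$. It has \emph{finite energy} if it lies in $\Ds$, the space of functions in $L^{p_s^*}(\RN)$ with finite Gagliardo seminorm $[\,\cdot\,]$.

For the Laplacian, Caffarelli, Gidas and Spruck \cite{CGS} classified the positive entire solutions without any hypothesis at infinity. The local form of their theorem is Schoen's Harnack inequality $\sup_{B_R}u\cdot\inf_{B_R}u\le CR^{2-N}$, see \cite{LZ}, which underlies the compactness theory of Yamabe-type equations \cite{LZhu}. For the $p$-Laplacian, finite-energy solutions were classified by V\'etois \cite{V} and Sciunzi \cite{Sc}. Removing the energy assumption is a separate and harder problem, see for instance \cite{CMR,Ou}.

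In the fractional case with $p=2$, the classification is due to Chen, Li and Ou \cite{CLO} and the Harnack inequality to Jin, Li and Xiong \cite{JLX}. Both use conformal invariance. For $p\neq2$, Brasco, Mosconi and Squassina \cite{BMS} determined the decay of the Sobolev extremals. Li, Shen and Wang \cite{LSW1} obtained two-sided bounds for finite-energy solutions in the presence of a Hardy potential; their constant depends on the solution. Radial symmetry of finite-energy solutions was proved by Xu and Yang \cite{XY} for $p\le2$, and by Li, Shen and Wang \cite{LSW2} for all $p$. For subcritical exponents, Wang and Xie \cite{WX} showed that there is no positive entire solution at all. To our knowledge, at the critical exponent with $p\ne2$ all results so far assume finite energy or fast decay, and no a priori estimate is known.

We prove such an estimate under the standing assumption
\begin{equation}\label{range}
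1<p\le2\qquad\text{or}\qquad ps\ge p-1 .
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{range}. There is $C=C(N,s,p)$ such that every solution of \eqref{eq} in $B_{4R}$ satisfies
\[
\Big(\sup_{B_R}u\Big)\Big(\inf_{B_R}u\Big)^{p-1}\le CR^{-(N-ps)}
\qquad\text{and}\qquad \int_{B_R}u^{p_s^*}\,dx\le C .
\]
\end{theorem}

\begin{theorem}\label{thm2}
Assume \eqref{range}, and let $u\not\equiv0$ be an entire solution of \eqref{eq}.
\begin{enumerate}
\item $u$ has finite energy, and it is radially symmetric and strictly decreasing about some point $x_0$.
\item With $M=u(x_0)$ and $C=C(N,s,p)$,
\[
C^{-1}\le \frac{u(x)}{M}\Big(1+M^{\frac p{N-ps}}|x-x_0|\Big)^{\frac{N-ps}{p-1}}\le C\qquad\text{for all }x\in\RN .
\]
\end{enumerate}
Moreover, the entire solutions with $u(0)=\max u=1$ form a compact subset of $\Ds$.
\end{theorem}

\begin{remark}
Dilations of a Sobolev extremal show that the exponents in Theorem \ref{thm1} are optimal. Assumption \eqref{range} is used only in Section \ref{sec:flux}. We make no claim outside this range, and we do not address uniqueness or the equation with a Hardy potential.
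\end{remark}

Three difficulties have to be faced.
\begin{enumerate}
\item \emph{Slow decay.} The scaling allows entire solutions comparable to $|x|^{-(N-ps)/p}$ at infinity. There is no Kelvin transform and no ordinary differential equation with which to exclude them, even among radial functions.
\item \emph{No Green representation.} Schoen's blow-up analysis uses that the regular part of a Green function gives the Pohozaev boundary term a sign. Here the operator is nonlinear, and the Pohozaev integral of a blow-up limit need not converge.
\item \emph{Infinite energy.} Symmetrization arguments are global, whereas an entire solution could a priori contain infinitely many bubbles.
\end{enumerate}

For (i), we evaluate the Pohozaev flux of a radial singular solution at a minimum point of $|x|^{(N-ps)/p}u$ and show that it is strictly negative, whereas a limit of regular solutions has nonnegative flux. This is in the spirit of the estimates of Modica \cite{Mo} and Cabr\'e and Sire \cite{CS}, but uses no extension. For (ii), we renormalize the flux so that it becomes upper semicontinuous. We then prove that a superharmonic blow-up limit with an isolated pole and nonnegative flux is a multiple of the fundamental solution. For (iii), we use Brock's continuous Steiner symmetrization \cite{Br} followed by a stretching. This combination is taken from \cite{LSW2}; see also \cite{WX}, and \cite{CHVY,DV} for continuous symmetrization of nonlocal energies. We apply it to the potential of a truncated source. The outcome is that the total asymmetry is negligible compared with the energy. A decomposition theorem of Grigor'yan, Netrusov and Yau \cite{GNY} then yields annuli of large energy in which every blow-up limit is radial, and (i) and (ii) show that such annuli do not exist.

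Section \ref{sec:pre} contains local estimates and a compactness lemma. Sections \ref{sec:flux}, \ref{sec:mass} and \ref{sec:sym} treat (i), (ii) and (iii). Section \ref{sec:ann} gives estimates on long annuli, and the theorems are proved in Section \ref{sec:proofs}.

\medskip\noindent\textbf{Notation.} We put $L=(-\Delta_p)^s$, $k=|x-y|^{-N-ps}$, and
\[
\sigma=ps,\qquad q=p_s^*,\qquad a=\frac{N-\sigma}p=\frac Nq,\qquad \alpha=\frac{N-\sigma}{p-1},\qquad \Gamma(x)=|x|^{-\alpha}.
\]
We write $Df=f(x)-f(y)$, $\bar f=\frac12(f(x)+f(y))$ and $\Tail(u;x,r)^{p-1}=r^\sigma\int_{|y-x|>r}|u(y)|^{p-1}k\,dy$. For a given function $u$,
\[
m(x,r)=\inf_{B(x,r)}u,\qquad Q(x,r)=r^{N-\sigma}m(x,r)^{p-1},\qquad \omega(x,r)=r^am(x,r),
\]
and $x$ is omitted if $x=0$. The \emph{energy} of $u$ in a set is the integral of $u^q$ over it. The relation $f\asymp g$ means $cg\le f\le Cg$. We often use that $J(A)-J(B)\asymp(A-B)(|A|+|B|)^{p-2}$ for $A>B$.

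\section{Preliminaries}\label{sec:pre}

Equation \eqref{eq} and the energy are invariant under $u\mapsto r^au(r\,\cdot)$. The function $v=u(r\,\cdot)/m(r)$ solves $Lv=\lambda v^{q-1}$ with $\lambda=\omega(r)^{q-p}$.

\subsection{Known results}
Solutions of \eqref{eq} are locally bounded in $\Omega$. This follows from the De Giorgi iteration in \cite[Proposition 3.2]{LSW1}, which is local and does not need the Hardy term. We also use the following facts.

\begin{enumerate}[label=(K\arabic*)]
\item If $u\ge0$ in $\RN$, $Lu\ge0$ in $B(x,2r)$ and $0<\tau<N/\alpha$, then $\fint_{B(x,r)}u^\tau\le C_\tau m(x,r)^\tau$ (\cite[Theorem 1.2]{DKP}, localized as in \cite[Lemma 3.3]{LSW1}). Note that $N/\alpha>p-1$. In particular, infima over nearby balls of comparable radii are comparable.

\item Fix $\gamma$ with $s<\gamma<\min\{1,\frac\sigma{p-1}\}$. If $|Lu|\le F$ in $B(x,2r)$, then \cite{BLS,GL}
\[
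r^\gamma[u]_{C^\gamma(B(x,r))}\le C\big(\|u\|_{L^\infty(B(x,2r))}+\Tail(u;x,2r)+(r^\sigma F)^{\frac1{p-1}}\big).
\]

\item $L\Gamma=0$ in $\RN\setminus\{0\}$ \cite[Lemma 2.4]{LSW1}. Where a function is $C^2$ with nonzero gradient, its weak and pointwise fractional $p$-Laplacians agree, and continuous weak solutions of $LV=0$ are viscosity solutions \cite{KKL}. Hence, if $LV=0$ in $\RN\setminus\{0\}$ and $V$ touches $A\Gamma$, $A>0$, globally from above or from below at some $x\ne0$, then $V\equiv A\Gamma$.

\item Picone's inequality $J(A-B)(t_1^pA^{1-p}-t_2^pB^{1-p})\le|t_1-t_2|^p$ holds for $A,B>0$ and $t_i\ge0$. The best constant in Hardy's inequality $\mathcal C\int|\varphi|^p|x|^{-\sigma}\le[\varphi]^p$ on $C_c^\infty(\RN\setminus\{0\})$ is
\[
\mathcal C=2\int_0^\infty\Big(2\sinh\frac{ah}2\Big)^pK(h)\,dh,\qquad K(h):=\int_{\Sp}(2\cosh h-2\theta_1)^{-\frac{N+\sigma}2}d\theta .
\]
See \cite{FS} and \cite[Lemmas 2.4 and 2.6]{LSW1}.

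\item If $u$ solves \eqref{eq}, $0\le\eta\in C_c^\infty(\Omega)$ and $\delta>0$, then
\[
[\eta u]^p\le(1+\delta)\int\eta^pu^q+C_\delta\iint u(x)^p|D\eta|^pk .
\]
This follows by testing with $\eta^pu$ and using the two-point inequality in Step 1 of the proof of \cite[Proposition 4.1]{LSW1}.
\end{enumerate}

\subsection{Local estimates}
Fix $\nu\in(0,p-1)$ with $(1+\nu)(p-1)<N/\alpha$.

\begin{lemma}\label{lem:super}
Let $0\le u\not\equiv0$ and $Lu\ge0$ in $B_{4r}$. Then $m(r)>0$ and
\begin{gather}
\Tail(u;0,r)\le Cm(r),\qquad Lu(B_r)\le CQ(r),\label{tail}\\
\iint_{B_{3r/2}\times B_{3r/2}}\frac{|Du|^p\,k}{\max\{u(x),u(y)\}^{1+\nu}}\le Cr^{N-\sigma}m(r)^{p-1-\nu}.\label{neg}
\end{gather}
If $u$ solves \eqref{eq} in $B_{4r}$, then $\omega(r)\le C$.
\end{lemma}
\begin{proof}
Let $r=1$, and replace $u$ by $u+\ve$ in the negative powers below. Test with $\eta^pu^{1-p}$, where $\eta$ is a cutoff supported in $B_{1/2}$. On $B_1\times B_1$ use Picone's inequality. For $y\notin B_1$ use $J(1-t)\le C-ct^{p-1}$ with $t=u(y)/u(x)$. This gives
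\[
\langle Lu,\eta^pu^{1-p}\rangle+c\Tail(u;0,1)^{p-1}\int\eta^pu^{1-p}\le C .
\]
By Jensen's inequality and (K1), $\int\eta^pu^{1-p}\ge cm(1)^{1-p}$. We obtain the tail bound, hence $m(1)>0$, and for solutions $m(1)^{q-p}\le C$.

Let $A>B>0$ and $\ve=\frac\nu2\frac{A-B}A$. Since $t_1^p\le(1+\ve)t_2^p+C\ve^{1-p}|t_1-t_2|^p$ and $B^{-\nu}\ge(1+2\ve)A^{-\nu}$,
\[
J(A-B)(t_1^pA^{-\nu}-t_2^pB^{-\nu})\le-c\,t_2^p(A-B)^pA^{-1-\nu}+CA^{p-1-\nu}|t_1-t_2|^p .
\]
Now test with $\eta^pu^{-\nu}$, where $\eta=1$ on $B_{3/2}$ and $\supp\eta\subset B_{7/4}$. Pairs with $y\notin B_2$ contribute at most $C\int_{B_2}u^{p-1-\nu}$, so (K1) gives \eqref{neg}. By H\"older's inequality, \eqref{neg} and (K1), for $0<\ve\le3$,
\begin{equation}\label{equi}
\iint_{x,y\in B_{3/2},\ |x-y|<\ve}|Du|^{p-1}|x-y|\,k\le C\ve^{1-s}m(1)^{p-1}.
\end{equation}
Testing with a cutoff function and using \eqref{equi} and the tail bound, we get $Lu(B_1)\le Cm(1)^{p-1}$.
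\end{proof}

We shall use the following \emph{point selection with exponent} $\theta>0$. If $y$ maximizes $u(\xi)(r-|\xi-x|)^\theta$ over $\overline{B(x,r)}$ and $2d=r-|y-x|$, then
\begin{equation}\label{select}
u\le2^\theta u(y)\ \text{ in }B(y,d),\qquad u(y)\ge u(x),\qquad u(y)(2d)^\theta\ge u(x)r^\theta .
\end{equation}

\begin{lemma}\label{lem:harnack}
Let $u\not\equiv0$ solve $Lu=\lambda u^{q-1}$ in $B_{4r}$, with $\lambda\ge0$.
\begin{enumerate}
\item If $\lambda u^{q-p}\le Hr^{-\sigma}$ in $B_{2r}$, then $\sup_{B_r}u+r^\gamma[u]_{C^\gamma(B_r)}\le C_Hm(r)$.
\item There is $\ve_*>0$ such that $\lambda=1$ and $\int_{B_r}u^q\le\ve_*$ imply $u(0)\le Cr^{-a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $x\in B_{3r/2}$, select $y$ and $d$ in $B(x,r/2)$ with $\theta=\frac N{p-1}$. By (K2) and \eqref{tail}, $u\ge u(y)/2$ in $B(y,c_Hd)$. Hence
\[
u(x)^{p-1}r^N\le Cu(y)^{p-1}d^N\le C_H\int_{B_{2r}}u^{p-1}\le C_Hr^Nm(r)^{p-1}.
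\]
The H\"older bound follows from (K2).

(ii) Suppose $r^au(0)$ is large, and select $y$ with $\theta=a$. By (i), $u\ge cu(y)$ in the ball $B(y,u(y)^{-1/a})\subset B_r$. This ball carries energy at least $c$.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:comp}
Let $v_j\ge0$ solve $Lv_j=\lambda_jv_j^{q-1}$ in $B_{R_j}$, where $R_j\to\infty$, $0\le\lambda_j\to\lambda$ and $m_j(1)\le C$. Along a subsequence, $v_j\to v$ a.e., and the following hold.
\begin{enumerate}
\item $v_j^{p-1}\to v^{p-1}$ in $L^1((1+|x|)^{-N-\sigma}dx)$, and $J(Dv_j)D\varphi\,k\to J(Dv)D\varphi\,k$ in $L^1(\R^{2N})$ for $\varphi\in C_c^\infty(\RN)$. In particular $Lv_j\to Lv$ weakly as measures.
\item In any open set where $\lambda_jv_j^{q-p}$ is locally uniformly bounded, $v_j$ is bounded in $C^\gamma_{\rm loc}$ and $Lv=\lambda v^{q-1}$.
\item Let $\psi\in C^2(O)$ have finite tail and satisfy $L\psi\le0$ weakly in an open set $O$. If $\psi\le v$ a.e.\ outside a compact subset of $O$, then $\psi\le v$ a.e.
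\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{neg}, $v_j^{(p-1-\nu)/p}$ is bounded in $W^{s,p}_{\rm loc}$, which gives a.e.\ convergence. Then (i) follows from Vitali's theorem, using (K1), the tail bound on large balls, and \eqref{equi}. Assertion (ii) follows from Lemma \ref{lem:harnack}(i).

For (iii), let $0\le\theta\in C_c^\infty(O)$ equal $1$ on the compact set, and put $h_j=\min\{(\psi-v_j)_+,1\}$. Testing with $\theta h_j$ gives
\[
\iint\big(J(D\psi)-J(Dv_j)\big)\big(\bar\theta\,Dh_j+\bar h_j\,D\theta\big)k\le0 .
\]
The part containing $Dh_j$ is nonnegative, and the other part converges by (i). The limit $h$ of $h_j$ satisfies $\theta h=h$, so Fatou's lemma gives $\iint(J(D\psi)-J(Dv))Dh\,k\le0$. This integrand is nonnegative, and it is positive where $Dh\neq0$. Hence $h=0$.
\end{proof}

\section{The Pohozaev flux}\label{sec:flux}

\subsection{Definition and semicontinuity}
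Let $\eta\in C_c^\infty(\RN)$ be radial, with $\eta(0)\in\{0,1\}$ and $\supp\nabla\eta\subset\{r_1\le|x|\le r_2\}$, $r_1>0$. Put $X=\eta(x)x$ and $\cK=\dv_x(X(x)k)+\dv_y(X(y)k)$, so that $|\cK|\le Ck$. For $A,B\ge0$ define a function of $(x,y)$ by
\[
\Pi(A,B)=\frac1p|A-B|^p\cK-aJ(A-B)\big(\eta(x)A-\eta(y)B\big)k .
\]
Let $\cN=\{r_1/\Lambda_0\le|x|\le\Lambda_0r_2\}$, where $\Lambda_0=\Lambda_0(N,\sigma)$ is large. The complement $Z$ of $\cN$ has an \emph{inner} and an \emph{outer} component. By the homogeneity of $k$, $\Pi\equiv0$ if $x$ and $y$ are both in $B_{r_1}$ or both outside $B_{r_2}$. For $x\in Z$ one finds
\[
\Pi(1,0)=\tfrac1p\dv_y\big((\eta(y)-\eta(x))\,y\,k\big),
\]
whose integral in $y$ vanishes. We therefore set $\Pi^\sharp(A,B)=\Pi(A,B)-\one_Z(x)\Pi(A,0)-\one_Z(y)\Pi(0,B)$. For the equation $Lv=\lambda v^{q-1}$, the \emph{flux} of $v$ is
\[
P_\eta(v)=\iint\Pi^\sharp(v(x),v(y))\,dx\,dy-\frac\lambda q\int v^q\,x\cdot\nabla\eta .
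\]

For $x\in Z$ and $y\in\cN$ we have $|\Pi^\sharp|\le C(A+B)^{p-1}B(1+|x|)^{-N-\sigma}$. For $x$ inner and $y$ outer, $\Pi^\sharp=0$ if $\eta(0)=0$. If $\eta(0)=1$, put $G=|A-B|^p-A^p-B^p$. Euler's identity $A\partial_AG+B\partial_BG=pG$ gives
\begin{equation}\label{inout}
\Pi^\sharp=\frac kp\Big[(\sigma+x\cdot\nabla_x\log k)\,G+aB\,\partial_BG\Big]\le-c\,AB(A+B)^{p-2}k ,
\end{equation}
because $|x\cdot\nabla_x\log k|\le\sigma/2$, $\partial_BG\le0$ and $G\le-\max\{A,B\}^{p-1}\min\{A,B\}$. Thus $P_\eta(v)\in[-\infty,\infty)$ is defined whenever $v\ge0$ has finite tail and $v\in C^\gamma(\cN)$. Enlarging $\cN$ within a region where $v$ is $C^\gamma$ does not change its value.

\begin{lemma}\label{lem:poh}
\begin{enumerate}
\item If $v>0$ is $C^\gamma$ near $\cN\cup\supp\eta$ and solves $Lv=\lambda v^{q-1}$ near $\supp\eta$, then $P_\eta(v)=0$.
\item $P_\eta$ is upper semicontinuous along sequences that converge as in Lemma \ref{lem:comp}(i) and are bounded in $C^\gamma(\cN)$.
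\end{enumerate}
In particular, the limit $v$ in Lemma \ref{lem:comp} satisfies $P_\eta(v)\ge0$ whenever Lemma \ref{lem:comp}(ii) applies near $\cN$.
\end{lemma}
\begin{proof}
Assertion (ii) follows from dominated convergence, together with Fatou's lemma for the pairs in \eqref{inout}.

For (i), let $O$ be a bounded neighbourhood of $\supp\eta$ on which $v$ is $C^\gamma$. Put $v_t=v\circ(\mathrm{id}+tX)^{-1}$ and $w_t=v_t-v$. Changing variables, we get
\begin{equation}\label{domvar}
\frac1p\iint\big(|Dv_t|^p-|Dv|^p\big)k-\frac\lambda q\int(v_t^q-v^q)=tS+O(t^2),
\end{equation}
where $S=\frac1p\iint|Dv|^p\cK-\frac\lambda q\int v^q\dv X$. Here, for $y\notin O$, we subtract $v(y)^p$ from the integrands, and similarly for $x\notin O$; this makes them integrable and does not affect the left side. By the equation, the left side of \eqref{domvar} equals $D_t+O(\|w_t\|_2^2)$, where
\[
D_t=\iint\Big(\frac1p|Dv_t|^p-\frac1p|Dv|^p-J(Dv)Dw_t\Big)k\ge0 .
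\]

We claim that $\|w_t\|_2^2=o(t)$. If $p>2$, then $\gamma>s>\frac12$ by \eqref{range}, and the claim is clear. If $p\le2$, then $D_t\ge c\iint_{O\times O}|Dw_t|^2k$, so the last integral is at most $C|t|+C\|w_t\|_2^2$. Suppose $\|w_t\|_2^2\ge c|t|$ along a sequence. Then $w_t/\|w_t\|_2$ is bounded in $H^{\sigma/2}(O)$, hence precompact in $L^2$. But it tends to $0$ in distributions, since $\int w_t\varphi=O(t)$ for smooth $\varphi$. This contradiction proves the claim.

Thus $tS\ge o(t)$ for both signs of $t$, and $S=0$. Since $a=N/q$, subtracting $a$ times the identity $\langle Lv,\eta v\rangle=\lambda\int\eta v^q$ gives $P_\eta(v)=0$.
\end{proof}

\subsection{A Modica-type inequality}
We first estimate the kernel $K$ of (K4). It is decreasing, and $|K'|\le CK(1+1/h)$.

\begin{lemma}\label{lem:kernel}
If $\sigma\ge p-1$, then $\displaystyle-\frac{K'(h)}{K(h)}\ge\frac{N-\sigma}2+\frac{a(p-1)}{e^{ah}-1}$ for all $h>0$.
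\end{lemma}
\begin{proof}
Put $\mu=\frac{N+\sigma}2$, $\beta=1+\sigma$ and $\kappa=\mu(\mu-\beta-1)$. Integrating the $\theta$-derivative of $(1-\theta^2)^{\frac{N-1}2}(\cosh h-\theta)^{-\mu-1}$ over $(-1,1)$ gives $K''+(\beta+1)\coth h\,K'=\kappa K$. So $y=-K'/K$ satisfies
\[
y'=y^2-(\beta+1)\coth h\;y-\kappa,\qquad y=\mu+O(e^{-h})\quad\text{as }h\to\infty .
\]
Suppose that $Y=\mu+O(e^{-h})$ and $Y'\ge Y^2-(\beta+1)\coth h\;Y-\kappa$. Then $(Y-y)'\ge(N-2+O(e^{-h}))(Y-y)$. Since $Y-y\to0$ and $N\ge2$, it follows that $Y\le y$ on $(0,\infty)$.

If $b=\mu/\beta\ge1$, take $Y=\mu\coth(bh)$. The differential inequality reduces to $b\sinh h\le\sinh(bh)\cosh((b-1)h)$, which is true. The expression $\mu\coth(\mu h/\beta)$ increases in $\mu$ and in $\beta$. As $\mu\ge\frac{ap}2$ and $\beta\ge p$, we get $Y\ge\frac{ap}2\coth\frac{ah}2=\frac{N-\sigma}2+\frac{ap}{e^{ah}-1}$.

If $\mu<\beta$, take $Y=\mu+\beta(\coth h-1)$. The differential inequality reduces to $\sigma(\beta-\mu)(\coth h-1)\ge0$. Moreover $Y\ge\frac{N-\sigma}2+\sigma\coth h\ge\frac{N-\sigma}2+\frac{p-1}h$, and $\frac1h\ge\frac a{e^{ah}-1}$.
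\end{proof}

Let $\cV$ be the class of solutions $v$ of \eqref{eq} in $\RN\setminus\{0\}$ such that $|x|^av$ lies between two positive constants and $P_\eta(v)\ge0$ for every nonincreasing $\eta$ with $\eta(0)=1$. By (K2) and Lemma \ref{lem:poh}(ii), the dilates of an element of $\cV$ are precompact in $C_{\rm loc}(\RN\setminus\{0\})$, and their limits lie in $\cV$.

\begin{proposition}\label{prop:modica}
No element of $\cV$ is radial and nonincreasing.
\end{proposition}
\begin{proof}
Suppose that $v=|x|^{-a}w(\log|x|)$ is such an element. After passing to a limit of dilates, $w_0:=w(0)=\min w>0$. The function $w$ is bounded and uniformly $C^\gamma$. For $h>0$ let
\[
\cL(\xi,\xi',h)=\frac1p\big|e^{ah/2}\xi-e^{-ah/2}\xi'\big|^pK(h).
\]
Put $t=\log|x|<t'=\log|y|$ and $h=t'-t$, and regard $\eta$ as a function of $t$. After integration over the angles, $k\,dx\,dy$ becomes $|\Sp|e^{(N-\sigma)(t+t')/2}K(h)\,dt\,dt'$. Hence $\Pi\,dx\,dy$ becomes
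\[
|\Sp|\Big[\big(\dot\eta(t)+\dot\eta(t')\big)\cL+\big(\eta(t')-\eta(t)\big)\partial_h\cL\Big]dt\,dt' ,
\]
evaluated at $(w(t),w(t'),h)$. No renormalization is needed, since $v\le C|x|^{-a}$. By Fubini's theorem, $P_\eta(v)=|\Sp|\int\dot\eta\,T$, where
\begin{align*}
T(\tau)={}&2\iint_{t<\tau<t'}\partial_h\cL(w(t),w(t'),t'-t)+2\int_{-\infty}^\tau\cL(w(t),w(\tau),\tau-t)\,dt\\
&+2\int_\tau^\infty\cL(w(\tau),w(t'),t'-\tau)\,dt'-\frac{w(\tau)^q}q .
\end{align*}
The integrands are $O(e^{-\sigma h})$ for large $h$. For small $h$ we have $\cL=O(h^{\gamma p-1-\sigma})$ and $\partial_h\cL=O(h^{\gamma p-2-\sigma})$, with $\gamma p>\sigma$. So $T$ is continuous, and $P_\eta(v)\ge0$ for all admissible $\eta$ forces $T\le0$. We show that $T(0)>0$.

Define
\[
\Delta(\xi,\xi',h)=\cL(\xi,\xi',h)-\cL(\xi,w_0,h)-\cL(w_0,\xi',h)+\cL(w_0,w_0,h).
\]
Integrate the $h$-derivatives of the last three terms explicitly, and note that $2\int_0^\infty\cL(1,1,h)\,dh=\mathcal C/p$. This gives
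\begin{equation}\label{T0}
T(0)=2\iint_{t<0<t'}\partial_h\Delta(w(t),w(t'),t'-t)+\frac{\mathcal C}pw_0^p-\frac1qw_0^q .
\end{equation}
Picone's inequality yields $w_0^{q-p}\int|\varphi|^p|x|^{-\sigma}\le\int v^{q-p}|\varphi|^p\le[\varphi]^p$ for $\varphi\in C_c^\infty(\RN\setminus\{0\})$. Hence $w_0^{q-p}\le\mathcal C$, and the last two terms in \eqref{T0} have a positive sum. It remains to prove $\partial_h\Delta\ge0$.

Let $\xi=w(t)\ge w_0$ and $\xi'=w(t')$. Since $v$ is nonincreasing, $w_0\le\xi'\le e^{at'}w_0<e^{ah}w_0$. Therefore
\begin{align*}
-\Delta&=(p-1)K(h)\int_{w_0}^\xi\int_{w_0}^{\xi'}\big(e^{ah/2}\zeta-e^{-ah/2}\zeta'\big)^{p-2}d\zeta'd\zeta\\
&=\int_{w_0}^\xi K(h)e^{-\frac{a(p-2)h}2}\big(A^{p-1}-B^{p-1}\big)d\zeta ,
\end{align*}
where $A=e^{ah}\zeta-w_0\ge B=e^{ah}\zeta-\xi'>0$. If $p\le2$, the first line is nonincreasing in $h$. If $p>2$, we use $A^{p-2}-B^{p-2}\le(A^{p-1}-B^{p-1})/A$. The logarithmic $h$-derivative of the integrand in the second line is then at most
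\[
\frac{K'}K-\frac{a(p-2)}2+a(p-1)\frac{e^{ah}\zeta}{e^{ah}\zeta-w_0}\le\frac{K'}K+\frac{N-\sigma}2+\frac{a(p-1)}{e^{ah}-1}.
\]
This is nonpositive by Lemma \ref{lem:kernel}. So $T(0)>0$, a contradiction.
\end{proof}

\section{A positive mass theorem}\label{sec:mass}

In this section $\eta$ is a fixed radial nonincreasing cutoff with $\eta=1$ in $B_1$ and $\eta=0$ outside $B_2$. We put $\eta_r=\eta(\cdot/r)$ and $c_0=\langle L\Gamma,\eta\rangle$. The integrand defining $c_0$ is nonnegative, and $c_0\in(0,\infty)$.

\begin{definition}
Let $u_j\not\equiv0$ solve \eqref{eq} in $B_{R_j'}$. A sequence $(r_j)$ is a \emph{Green scale} if $r_j/R'_j\to0$, $\omega_j(r_j)\to0$, and every subsequential limit of $u_j(r_j\cdot)/m_j(r_j)$, in the sense of Lemma \ref{lem:comp}, is a positive multiple of $\Gamma$.
\end{definition}

These multiples lie between two positive constants, by (K1). If $(r_j)$ is a Green scale and $r_j'\asymp r_j$, then $(r_j')$ is also a Green scale. Since $L\Gamma=c_0\delta_0$, Lemma \ref{lem:comp}(i) shows that at a Green scale, for each fixed $\Lambda>1$,
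\begin{equation}\label{green}
\int_{B_{r_j}}u_j^{q-1}\asymp Q_j(r_j),\qquad\int_{r_j/\Lambda<|x|<\Lambda r_j}u_j^{q-1}=o(Q_j(r_j)).
\end{equation}

\begin{proposition}\label{prop:mass}
Let $u_j\not\equiv0$ solve \eqref{eq} in $B_{R'_j}$, with $r_j/R_j'\to0$ and $\omega_j(r_j)\to0$. Suppose that, for some $H$ and some $\Lambda_j\to\infty$,
\[
u_j(x)\le H|x|^{-a}\quad\text{and}\quad\omega_j(|x|)\ge\omega_j(r_j)/H\qquad\text{for }r_j/\Lambda_j\le|x|\le r_j .
\]
Then $(r_j)$ is a Green scale.
\end{proposition}
\begin{proof}
Let $v$ be a limit of $u_j(r_j\cdot)/m_j(r_j)$. By Lemmas \ref{lem:harnack}, \ref{lem:comp} and \ref{lem:poh},
\[
Lv=0\ \text{ and }\ v\ge|x|^{-a}/H\quad\text{in }B_1\setminus\{0\},\qquad P_{\eta_r}(v)\ge0\quad\text{for small }r .
\]
Also $v(x)\le C\inf_{B_{|x|}}v$ for $|x|\le\frac23$, with the corresponding scaled $C^\gamma$ bounds. Put $v_r=r^\alpha v(r\,\cdot)$. We must show that $v$ is a multiple of $\Gamma$.

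\emph{Step 1: $v/\Gamma$ has a finite limit at $0$.} This is a blow-up argument of the kind used in \cite{KV} and \cite{LSW2}. Let $\psi=\Gamma$ outside $B_{r/2}$ and $\psi=\Lambda\Gamma(r)$ in $B_{r/2}$. Since $\Gamma^{p-1}$ is locally integrable, $L\psi\le L\Gamma=0$ in $\{|x|>r\}$ for a large constant $\Lambda$ independent of $r$. Apply Lemma \ref{lem:comp}(iii) to $\kappa\psi-\delta$, where $\kappa=\inf_{B_{2r}}v/(\Lambda\Gamma(r))$, and let $\delta\to0$. We get $v\ge\kappa\Gamma$ outside $B_r$. Evaluation at $|x|=\frac12$ gives $\kappa\le C$, and so $v\le C\Gamma$ in $B_{1/2}$.

Let $A_-$ and $A_+$ be the lower and upper limits of $v/\Gamma$ at $0$. Every limit $V$ of $v_r$ as $r\to0$ satisfies $LV=0$ in $\RN\setminus\{0\}$, $A_-\Gamma\le V\le A_+\Gamma$, and $\langle LV,\eta\rangle=Lv(\{0\})$. Along suitable sequences, $V$ touches $A_\pm\Gamma$ on the unit sphere. Then $V=A_\pm\Gamma$, by (K3), or by Harnack's inequality if $A_\pm=0$. Hence $c_0A_-^{p-1}=c_0A_+^{p-1}$, and $A:=A_-=A_+$.

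\emph{Step 2: $A>0$.} Suppose $A=0$. For $\ell>\ell_0:=\sup_{1/4\le|x|\le1/2}v$, let $\varphi=\min\{(v-\ell)_+,1\}\one_{B_{1/2}}$ and test with $(1-\eta_r)\varphi$. The term containing $D\eta_r$ is bounded by $\iint|Dv_r|^{p-1}|D\eta|k$, which tends to $0$. In the remaining term, pairs in $B_{1/2}\times B_{1/2}$ contribute at least $c(\ell-\ell_0)^{p-1}\int\varphi$, and the other pairs contribute at least $-C\int\varphi$. So $\varphi=0$ for large $\ell$. This contradicts $v\ge|x|^{-a}/H$.

From now on we divide $v$ by $A$. Lemma \ref{lem:comp}(iii), applied to $(1-\delta)\Gamma-\delta$, gives
\[
\phi:=v-\Gamma\ge0\quad\text{a.e.\ in }\RN .
\]
We shall build barriers from the following consequence of $L\Gamma=0$: for increasing $\Phi$,
\begin{equation}\label{Phi}
L[\Phi(\Gamma)](x)=2\int\Big[J\big(D\Phi(\Gamma)\big)-J\big(\Phi'(\Gamma(x))D\Gamma\big)\Big]k\,dy .
\end{equation}

\emph{Step 3: $\phi$ is bounded in $B_{1/2}$.} Let
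\[
g(t)=\int_{|y|>1/2}v\,(t+v)^{p-2}|y|^{-N-\sigma}dy,\qquad b(t)=t^{-N/\alpha}g(t).
\]
The function $t^\vartheta b(t)$ is nonincreasing, where $\vartheta=N/\alpha-(p-2)_+>0$. Since $P_{\eta_r}(v)>-\infty$, \eqref{inout} shows that
\begin{equation}\label{dini}
\int_{B_{1/2}}\Gamma\,g(\Gamma)\,dx<\infty,\qquad\text{that is,}\qquad\int_1^\infty b(t)\,dt<\infty .
\end{equation}
Given $M_1>0$, choose $t_0$ with $M_1b(t_0)\le1$. For $\delta\in(0,1)$ let $\Phi'(t)=1+\delta+M_1b(\max\{t,t_0\})$. Then $\Phi$ is concave, so the integrand in \eqref{Phi} is nonnegative. Let $t=\Gamma(x)\ge8t_0$. For $y$ with $t/8\le\Gamma(y)\le t/4$, the two arguments of $J$ in \eqref{Phi} are comparable to $t$ and differ by at least $cM_1tb(t)$. Hence
\[
L[\Phi(\Gamma)](x)\ge cM_1t^{p-1}b(t)|x|^{-\sigma}=cM_1g(t).
\]
Adding $v\one_{\{|y|>1/2\}}$ to $\Phi(\Gamma)$ lowers the operator at small $x$ by at most $Cg(t)$, with $C$ independent of $M_1$. So, for large $M_1$, the sum $\psi$ is a supersolution in a punctured ball $B_\rho\setminus\{0\}$, with $\rho$ independent of $\delta$. Choose $\Phi(0)\ge\sup_{\rho/2\le|x|\le1/2}v$. Then $v\le\psi$ outside $B_{\rho/2}$, and also near $0$ by Step 1. By comparison, $v\le\psi$ everywhere. Letting $\delta\to0$ and using \eqref{dini}, we get $\phi\le C$ in $B_{1/2}$.

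\emph{Step 4: the regular part.} Let $c(r)=\inf_{B_{2r}}\phi$ and $c_*=\lim_{r\to0}c(r)$. We claim that $\phi(r\,\cdot)\to c_*$ locally in measure, and that $c_*=0$ only if $\phi=0$ a.e.

Let $M_2=1+\sup_{B_{1/2}}\phi$ and $\hat\phi=\min\{\phi,M_2\}$, and put
\[
I_\pm(r)=r^\sigma\int_{|y|>2r}\big(\hat\phi-c(r)\big)_\pm|y|^{-N-\sigma}dy .
\]
For small $r$ and $0<\kappa\le M_2$, let $\psi=\Gamma+c(r)+\kappa\eta_{r/4}$ in $B_{2r}$ and $\psi=\Gamma+\hat\phi$ outside $B_{2r}$. The function $\eta_{r/4}$ is a smooth function of $\Gamma$, so \eqref{Phi} and Taylor's formula give $|L(\Gamma+\kappa\eta_{r/4})|\le C\kappa r^{-\sigma}\Gamma^{p-2}$ in $B_r\setminus\{0\}$. For $|x|<r$ and $|y|>2r$ we have $D\Gamma\asymp\Gamma(x)\gg M_2$. Therefore
\[
L\psi\le r^{-\sigma}\Gamma^{p-2}\big(C\kappa+CI_-(r)-cI_+(r)\big)\quad\text{in }B_r\setminus\{0\}.
\]
If the bracket is nonpositive, Lemma \ref{lem:comp}(iii) applied to $(1-\delta)\psi$ gives $\psi\le v$, and so $c_*\ge c(r)+\kappa$. Letting $\kappa$ decrease to $c_*-c(r)$, we conclude that
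\[
I_+(r)\le C\big(c_*-c(r)\big)+CI_-(r).
\]
If $c_*=0$, the right side vanishes for all small $r$, so $\phi=0$. In general $I_-(r)\to0$ by dominated convergence, and hence $I_+(r)\to0$. Thus $\hat\phi(r\,\cdot)\to c_*$ in $L^1_{\rm loc}(\{|y|>2\})$. Replacing $r$ by fixed multiples of $r$ proves the claim.

\emph{Step 5: $P_{\eta_r}(v)\to-ac_0c_*$ as $r\to0$.} Together with $P_{\eta_r}(v)\ge0$ and Step 4, this gives $v=\Gamma$ and ends the proof.

By Lemma \ref{lem:poh}(i), $P_\eta(\Gamma)-P_{\eta_r}(\Gamma)=P_{\eta-\eta_r}(\Gamma)=0$. By scaling, $P_{\eta_r}(\Gamma)=r^{-\alpha}P_\eta(\Gamma)$. Hence $P_\eta(\Gamma)=0$, and for constants $\kappa\ge0$,
\begin{equation}\label{model}
P_\eta(\Gamma+\kappa)=-ac_0\kappa .
\end{equation}
Let $\tilde v=v$ in $B_{1/2}$ and $\tilde v=\Gamma+c_*$ outside $B_{1/2}$. We have $|\Pi(A,B)-\Pi(A,0)-\Pi(0,B)|\le CAB(A+B)^{p-2}k$. So \eqref{dini} gives
\[
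|P_{\eta_r}(v)-P_{\eta_r}(\tilde v)|\le C\int_{B_{Cr}}\Gamma\,\big(g(\Gamma)+\Gamma^{p-2}\big)\longrightarrow0 .
\]
Also $|L\tilde v|\le C(g(\Gamma)+\Gamma^{p-2})$ near $0$. Put
\[
\ve=r^\alpha,\qquad V=\ve\,\tilde v(r\,\cdot),\qquad V_0=\Gamma+\ve c_*,\qquad \xi=V-V_0 .
\]
Then $P_\eta(V)=\ve P_{\eta_r}(\tilde v)$. By Steps 3 and 4, $\xi/\ve$ is bounded and tends to $0$ locally in measure. Since $b$ is decreasing and integrable, $tb(t)\to0$, and therefore $LV=o(\ve)$ locally uniformly in $\RN\setminus\{0\}$. In view of \eqref{model}, it suffices to show that $P_\eta(V)-P_\eta(V_0)=o(\ve)$.

Write $J(DV)-J(D\Gamma)=W\,D\xi$, where $W\asymp(|DV|+|D\Gamma|)^{p-2}$. Let $\theta\in C_c^\infty(\RN\setminus\{0\})$ be radial with $\theta=1$ on $\cN$. Test the difference of the equations for $V$ and $V_0$ with $\theta^2\xi$. Since $D\xi\,D(\theta^2\xi)=|D(\theta\xi)|^2-\xi(x)\xi(y)|D\theta|^2$,
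\[
\iint_{\cN\times\cN}W|D\xi|^2k\le o(\ve^2)+\iint W|\xi(x)\xi(y)|\,|D\theta|^2k .
\]
The function $W|D\theta|^2k$ has an integrable majorant independent of $r$. For $p\ge2$ this follows from $V\le C(1+\Gamma)$ and the $C^\gamma$ bounds. For $p<2$ it follows from $|D\theta|\le C|D\Gamma|$, which holds because $\theta$ is radial and which gives $W|D\theta|^2\le C|D\theta|^p$. By dominated convergence, $\iint_{\cN\times\cN}W|D\xi|^2k=o(\ve^2)$.

On $\cN\times\cN$ we write $D(\eta V)=\bar\eta\,DV+\bar V D\eta$ and use $|D\eta|\le C|D\Gamma|$. The integrands of $P_\eta(V)$ and $P_\eta(V_0)$ then differ by at most
\[
CW|D\xi|\,(|DV|+|D\Gamma|)\,k+C|D\Gamma|^p|\bar\xi|\,k .
\]
The integral of this is $o(\ve)$, by the Cauchy--Schwarz inequality and the $C^\gamma$ bounds. For all other pairs with $\Pi\not\equiv0$, the ratio of $|x|$ and $|y|$ stays away from $1$. There the integrands differ by at most $C(1+\Gamma(x)+\Gamma(y))^{p-1}(|\xi(x)|+|\xi(y)|)k$, whose integral is $o(\ve)$ by dominated convergence.
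\end{proof}

\section{Symmetrization with a truncated source}\label{sec:sym}

\subsection{A measure of asymmetry}
Let $z\ge0$ be continuous on an open set $G$. For $e\in\Sp$ write $x=(x_1,x')$ with $x_1=x\cdot e$ and $x'\in e^\perp$. A \emph{piece} of level $\ell$ on the line $x'$ is a nonempty set $I=\{z>\ell\}\cap\Sigma$, where $\Sigma\subset G$ is a compact segment of that line and $z<\ell$ at both endpoints of $\Sigma$. Let $|I|$ be its length and $c_I$ the $x_1$-coordinate of its barycentre. Put
\[
\Theta=\sup\frac{|I||I'|(c_I-c_{I'})^2}{\diam(\Sigma\cup\Sigma')^{N+\sigma+2}},
\]
where the supremum is over pieces $I$ of level $\ell$ on the line $x'$ and $I'$ of level $\ell'$ on the line $y'$, and $\sup\emptyset=0$. Define
\[
\cA(z;G)=\fint_{\Sp}\iint_{0<\ell'<\ell}(\ell-\ell')^{p-2}\iint\Theta\,dx'dy'\,d\ell'd\ell\,de .
\]
This quantity increases with $G$ and is invariant under the symmetries of \eqref{eq}. On each line, $\{z=\ell\}$ has zero length for a.e.\ $\ell$. So, by Fatou's lemma, $\cA$ is lower semicontinuous under locally uniform convergence of $z$ and exhaustion of $G$.

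\begin{lemma}\label{lem:rigid}
Let $u$ be a bounded positive entire solution and $G=\RN$, or let $u\in\cV$ and $G=\RN\setminus\{0\}$. If $\cA(u;G)=0$, then $u$ is radial and nonincreasing about some point, which is the origin in the second case.
\end{lemma}
\begin{proof}
For a.e.\ $e$ and a.e.\ line parallel to $e$, we have $\liminf u=0$ at both ends of the line. In the first case this holds because $\fint_{B(x,d)}u^{p-1}\to0$ as $d\to\infty$, by (K1) and Lemma \ref{lem:super}. So the superlevel sets on such a line are unions of pieces.

For a.e.\ $e$ there is a number $c(e)$ such that, for a.e.\ line and level, all pieces have barycentre $c(e)$. Disjoint pieces of the same level on the same line have different barycentres. Hence no point of $\{u<\ell\}$ lies between two points of $\{u>\ell\}$. By continuity, on every line parallel to $e$, the function $u$ is symmetric about $x_1=c(e)$ and nonincreasing in $|x_1-c(e)|$.

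The sets $\{u>\ell\}$, $\ell>0$, are bounded. This is clear for $u\in\cV$. In the first case they are convex, and their recession cones are invariant under all reflections; these cones are trivial because $\inf u=0$. So all the hyperplanes of symmetry pass through the centroid of one such set, and the lemma follows.
\end{proof}

\subsection{The basic inequality}
Let $u$ be a bounded positive entire solution or an element of $\cV$. Let $\Omega$ be a bounded open set on which $u$ is bounded, and put $E=\int_\Omega u^q$. Let $z\in\Ds$ be the solution of
\[
Lz=f:=u^{q-1}\one_\Omega\quad\text{in }\RN ,
\]
obtained by minimization. As $f$ is bounded with compact support, $z$ is bounded. By (K2) it is uniformly continuous, so it tends to $0$ at infinity. By comparison, $0\le z\le u$. Let $n_e(x)$ be the infimum of $u$ on the maximal segment in $\Omega$ that starts at $x$ in the direction $e$, and put
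\[
\mathcal B=\int_\Omega\fint_{\Sp}n_e(x)^q\,de\,dx .
\]

\begin{proposition}\label{prop:steiner}
For all disjoint open sets $G_1,\dots,G_n$,
\[
\sum_i\cA(z;G_i)\le C\int_\Omega(u^q-z^q)+C\mathcal B .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the flow on a line.} For a finite union $A\subset\R$ of bounded open intervals, Brock's flow $S_t$ moves the centre $c$ of each interval to $e^{-t}c$ and merges intervals when they meet. Put $T_tA=e^tS_tA$. Under $T_t$, each interval keeps its centre and its length grows like $e^t$, until it merges with another one. Therefore:
\begin{itemize}
\item $T_t$ preserves inclusions and barycentres, and $|T_tA|=e^t|A|$;
\item $T_tA$ contains $A$ and lies within distance $(e^t-1)|A|$ of $A$;
\item for a bounded kernel $\kappa$ that is even and nonincreasing in $|h|$,
\begin{equation}\label{riesz}
\mathcal Q_\kappa(S_tA,S_tB)\ge\mathcal Q_\kappa(A,B),\qquad\text{where }\mathcal Q_\kappa(A,B)=\int_A\int_B\kappa(x_1-y_1).
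\end{equation}
\end{itemize}
The last property holds because the interaction of two intervals is a nonincreasing function of the distance between their centres. For a bounded open set $A$, define $T_tA$ as the union of the sets $T_tA_0$ over finite unions $A_0\Subset A$. All these properties persist. Parts of $A$ at positive distance from each other evolve independently for small $t$.

Taking $\kappa(h)=-\min\{h^2,\Lambda\}$ with $\Lambda$ large and $B=A$ in \eqref{riesz}, we see that $S_t$ does not increase the variance of a set. Hence
\begin{equation}\label{quad}
\int_A\int_B(x_1-y_1)^2-\int_{S_tA}\int_{S_tB}(x_1-y_1)^2\ge(1-e^{-2t})|A||B|(c_A-c_B)^2 .
\end{equation}

\emph{Step 2: the energy of the competitor.} Fix $e$. Define $z_t\ge z$ by applying $T_t$ to the superlevel sets of $z$ on each line parallel to $e$, and define $S_tz$ in the same way with $S_t$. Then $[z_t]^p=\iint|DS_tz|^p\kappa_t(x_1-y_1)$, where
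\[
\kappa_t(h)=e^{2t}\big(e^{2t}h^2+|x'-y'|^2\big)^{-\frac{N+\sigma}2}.
\]
Let $A=\{z(\cdot,x')>\ell\}$ and $B=\{z(\cdot,y')>\ell'\}$. By the layer-cake formula,
\[
\iint|Dz|^p\kappa_t=2p(p-1)\iint_{0<\ell'<\ell}(\ell-\ell')^{p-2}\iint\Big(|A|\,\|\kappa_t\|_{L^1(\R)}-\mathcal Q_{\kappa_t}(A,B)\Big)dx'dy'\,d\ell'd\ell .
\]
By \eqref{riesz}, $[z_t]^p\le\iint|Dz|^p\kappa_t<\infty$.

To estimate the gain, choose in each $G_i$ one piece $I$ of $A$ and one piece $I'$ of $B$, where these exist, and let $d=\diam(\Sigma\cup\Sigma')$. For small $t$ the chosen pieces evolve independently of the rest, and \eqref{riesz} applies to every pair of parts of $A$ and $B$. For the pair $(I,I')$, apply \eqref{riesz} to $\kappa_t(h)+cd^{-N-\sigma-2}\min\{h^2,4d^2\}$, which is still nonincreasing in $|h|$, and then use \eqref{quad}. By Fatou's lemma,
\begin{equation}\label{upper}
\limsup_{t\to0^+}\frac{[z_t]^p-[z]^p}t\le\iint|Dz|^p\Big(2-(N+\sigma)\frac{(x_1-y_1)^2}{|x-y|^2}\Big)k-c\sum_i\cA_e(z;G_i).
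\end{equation}
Here $\cA_e$ denotes the integrand of the average over $e$ in the definition of $\cA$. The average over $e$ of the first term on the right is $\frac pq[z]^p$.

\emph{Step 3: the equation.} By convexity,
\[
\frac1p\big([z_t]^p-[z]^p\big)\ge\int f(z_t-z)=\int_0^\infty\!\!\int\!\int_{T_tA\setminus A}f\,dx_1\,dx'\,d\ell .
\]
Let $I$ be a piece of level $\ell$ with $\Sigma\subset\Omega$. For small $t$, the set $T_tI\setminus I$ lies in $\Sigma$ and has length $(e^t-1)|I|$. On this set $f\ge z^{q-1}\ge(\ell-o(1))^{q-1}$. Every $x\in\Omega$ with $\max\{n_e(x),n_{-e}(x)\}<\ell<z(x)$ belongs to such a piece, because $z\le u$. By Fatou's lemma,
\[
\liminf_{t\to0^+}\frac{[z_t]^p-[z]^p}t\ge\frac pq\int_\Omega\big(z^q-n_e^q-n_{-e}^q\big).
\]
Combine this with \eqref{upper}, average over $e$, and use $[z]^p=\int_\Omega u^{q-1}z\le E$.
\end{proof}

\begin{corollary}\label{cor:steiner}
Consider a sequence of such sets $\Omega$ with $E\to\infty$. Suppose that there are $\eta\in C_c^\infty(\Omega)$, $0\le\eta\le1$, with
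\begin{equation}\label{folner}
\int_\Omega(1-\eta)u^q+\iint u(x)^p|D\eta|^pk+\mathcal B=o(E).
\end{equation}
Then $\int_\Omega(u^q-z^q)+\sum_i\cA(z;G_i)=o(E)$, uniformly over families of disjoint open sets $G_i$.
\end{corollary}
\begin{proof}
By (K5), $[\eta u]^p\le(1+o(1))E$. Since $\int\eta u^q=\langle Lz,\eta u\rangle\le[z]^{p-1}[\eta u]$, we get $[z]^p\ge(1-o(1))E$. But $[z]^p\le E^{1-1/q}\|z\|_{L^q(\Omega)}$. Hence $\int_\Omega z^q\ge(1-o(1))E$, and Proposition \ref{prop:steiner} applies.
\end{proof}

\subsection{Two applications}

\begin{proposition}\label{prop:empty}
The class $\cV$ is empty.
\end{proposition}
\begin{proof}
Let $u\in\cV$ and $\Omega=\{1<|x|<R\}$, so that $E\asymp\log R$. Let $\eta$ be a standard cutoff equal to $1$ on $\{2\le|x|\le R/2\}$. The first two terms in \eqref{folner} are bounded as $R\to\infty$. The rays from $x$ that meet $\overline{B_1}$ form a fraction at most $C|x|^{1-N}$ of all rays, and the others reach $\partial B_R$. So $\fint n_e(x)^q\,de\le C|x|^{1-2N}+CR^{-N}$, and $\mathcal B$ is bounded as well.

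By Corollary \ref{cor:steiner}, there are sets $\Omega$ and annuli $G_j=\{t_j/j<|x|<jt_j\}\subset\Omega$ such that $\int_{G_j}(u^q-z^q)+\cA(z;G_j)\to0$. Dilate by $t_j$. By (K2), along a subsequence the dilates of $u$ and $z$ converge locally uniformly, and they have the same limit $v\in\cV$. Then $\cA(v;\RN\setminus\{0\})=0$. By Lemma \ref{lem:rigid}, this contradicts Proposition \ref{prop:modica}.
\end{proof}

For an annulus $\mathbb A=\{r\le|x-y|<\rho\}$, $0\le r<\rho$, write $2\mathbb A=\{r/2\le|x-y|<2\rho\}$. We use \cite[Theorem 1.1]{GNY}: for every finite nonatomic measure on $\RN$, of total mass $E>0$, and every integer $n\ge1$, there are $n$ annuli $\mathbb A_i$, each of mass at least $c_NE/n$, such that the $2\mathbb A_i$ are disjoint.

\begin{proposition}\label{prop:annuli}
Let $u$ be a bounded entire solution with $\int u^q=\infty$. There are annuli $\mathbb A_j$ with $\int_{\mathbb A_j}u^q\to\infty$ and with the following property. Suppose that $B(y_j,d_j)\subset2\mathbb A_j$, that $u\le Hu(y_j)$ in this ball, and that $d_j^au(y_j)\to\infty$. Then every subsequential limit of
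\begin{equation}\label{blow}
U_j(x)=u(y_j)^{-1}u\big(y_j+u(y_j)^{-1/a}x\big)
\end{equation}
is radial and nonincreasing about some point.
\end{proposition}
\begin{proof}
Let $E(R)=\int_{B_R}u^q$. By Lemma \ref{lem:super}, $E(R)\le C\int_{B_R}u^{q-1}\le CR^a$, so $E(R)/R^N\to0$. Hence there are $R_j\to\infty$ such that $E(\lambda R_j)\le\lambda^NE(R_j)$ for all $\lambda\ge1$. Write $E_j=E(R_j)$.

Take $\Omega=B_{(1+\delta)R_j}$ and a cutoff $\eta$ equal to $1$ on $B_{R_j}$. The layer $\Omega\setminus B_{R_j}$ has energy at most $C\delta E_j$. By H\"older's inequality on dyadic balls,
\[
\iint u(x)^p|D\eta|^pk\le C_\delta\sum_{i\ge1}2^{-iN}E(2^iR_j)^{p/q}\le C_\delta E_j^{p/q}.
\]
For $x\in B_{R_j}$, (K1) and Lemma \ref{lem:super} give
\[
\fint n_e(x)^q\,de\le u(x)^{q-p+1}\fint_{B(x,\delta R_j)}u^{p-1}\le C_\delta u(x)^{q-p+1}R_j^{-a(p-1)} .
\]
So $\mathcal B\le C\delta E_j+C_\delta E_j^{1-(p-1)/q}$. Thus \eqref{folner} holds if $\delta=\delta_j\to0$ slowly enough, and we may also require $\delta_j^{-N}=o(E_j^{1/2})$. Let $z_j$ be the corresponding potentials. Write the bound of Corollary \ref{cor:steiner} as $\ve_jE_j$, with $E_j^{-1}\le\ve_j\to0$.

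Apply the theorem of \cite{GNY} to $u^q\one_{B_{R_j}}dx$ with $n_j=\lceil\ve_j^{1/2}E_j\rceil$. Each annulus meets $B_{R_j}$. If its outer radius is at least $\delta_jR_j/4$, its double contains a ball of radius $\delta_jR_j/16$ lying in $B_{2R_j}$. So there are at most $C\delta_j^{-N}=o(n_j)$ annuli of this kind. The doubles of the others lie in $\Omega$. One of these, $\mathbb A_j$, satisfies
\[
\int_{\mathbb A_j}u^q\ge c\,\ve_j^{-1/2},\qquad\int_{2\mathbb A_j}(u^q-z_j^q)+\cA(z_j;\operatorname{int}2\mathbb A_j)\le C\ve_j^{1/2}.
\]

Let $U$ be a limit of \eqref{blow}. It is a bounded positive entire solution, by Lemma \ref{lem:comp}. The same rescalings of $z_j\le u$ are locally equicontinuous, by (K2) and \eqref{tail}, and so they also converge to $U$. Hence $\cA(U;\RN)=0$, and Lemma \ref{lem:rigid} applies.
\end{proof}

\section{Estimates on long annuli}\label{sec:ann}

\begin{lemma}\label{lem:energy}
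Let $u$ solve \eqref{eq} in $B_R$, and let $u\le H|x|^{-a}$ for $r\le|x|<R$. Then $\int_{r<|x|<R}u^q\le C_H$.
\end{lemma}
\begin{proof}
We first claim that there is $\Lambda=\Lambda(H)\ge8$ such that every $t\in[\Lambda r,R/\Lambda]$ has some $t'\in[t/\Lambda,\Lambda t]$ with $\omega(t')\le\omega(t)/2$. Otherwise there are $u_j$, $t_j$ and $\Lambda_j\to\infty$ with $\omega_j\ge\omega_j(t_j)/2$ on $[t_j/\Lambda_j,\Lambda_jt_j]$. If $\omega_j(t_j)\to0$, then $(t_j)$ is a Green scale by Proposition \ref{prop:mass}. But the limit is then at least $\frac12|x|^{-a}$ in $\RN$, which is false for a multiple of $\Gamma$. If $\omega_j(t_j)\ge c>0$ along a subsequence, then a limit of $t_j^au_j(t_j\cdot)$ lies in $\cV$, by Lemma \ref{lem:poh}. This contradicts Proposition \ref{prop:empty}.

Iterating the claim from any $t$ produces a chain that must leave $[\Lambda r,R/\Lambda]$. Recall that $\omega$ is bounded, and that it is comparable at comparable radii. So there is $\kappa=\kappa(H)>0$ with the following property. If the chain leaves on the right, then $\omega(t')\le C(t/t')^\kappa$ for $t\le t'\le R/\Lambda$. If it leaves on the left, then $\omega(t')\le C(t'/t)^\kappa$ for $\Lambda r\le t'\le t$. Let $t_*$ be the infimum of the starting points of the first kind, or $t_*=R/\Lambda$ if there are none. Then $\omega(t)\le C\min\{t/t_*,t_*/t\}^\kappa$ on $[\Lambda r,R/\Lambda]$. By Lemma \ref{lem:harnack}(i), $u\le C\omega(|x|)|x|^{-a}$ on the corresponding annulus. The two remaining end annuli have energy at most $CH^q\log\Lambda$.
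\end{proof}

The next proposition says that a Green scale propagates outwards unless it meets a much higher peak.

\begin{proposition}\label{prop:prop}
Let $u_j$ solve \eqref{eq} in $B_{R_j'}$, and let $r_j\le R_j$ with $R_j/R_j'\to0$. Suppose that $(r_j)$ is a Green scale and that $u_j\le H/Q_j(r_j)$ for $r_j\le|x|\le R_j$. Then $(R_j)$ is a Green scale, and $Q_j(R_j)/Q_j(r_j)$ is bounded.
\end{proposition}
\begin{proof}
We argue along subsequences, and may assume that $R_j/r_j\to\infty$. Since $\alpha(q-1)=N+\frac\sigma{p-1}$, we can fix $\beta$ with $a<\frac N{q-1}<\beta<\alpha$. Let $M_j(r)=\max_{|x|=r}u_j$. Call a radius $r$ \emph{regular} if
\[
M_j(r)\le r^{-a}\qquad\text{and}\qquad M_j(2r)\le2^{-\beta}M_j(r).
\]

Suppose that $t_j\in[2r_j,R_j/16]$ is a Green scale with $Q_j(t_j)\le CQ_j(r_j)$. By \eqref{green} and the bound on $u_j$, the energy of $u_j$ in $\{t_j/2<|x|<16t_j\}$ tends to $0$. By Lemmas \ref{lem:harnack}(ii) and \ref{lem:comp}(ii), the convergence to a multiple of $\Gamma$ is then uniform on $\{1\le|x|\le8\}$. Therefore
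\begin{equation}\label{step}
\text{all radii in }[t_j,4t_j]\text{ are regular for large }j .
\end{equation}

This applies to $t_j=2r_j$. Now let $t_j$ be the largest $t\le R_j/16$ such that all radii in $[2r_j,t]$ are regular. By Lemma \ref{lem:harnack}(i), $M_j\le Cm_j$ on $[4r_j,t_j/2]$. Hence
\[
M_j(r)\le C\Big(\frac{r_j}r\Big)^\beta m_j(r_j)\quad\text{and}\quad\omega_j(t_j)\le C\omega_j(r)\qquad\text{for }4r_j\le r\le t_j .
\]
So $(t_j)$ is a Green scale: this is clear if $t_j/r_j$ is bounded, and it follows from Proposition \ref{prop:mass} if $t_j/r_j\to\infty$. By \eqref{green} and $\beta(q-1)>N$,
\[
Q_j(t_j)\le C\int_{B_{t_j}}u_j^{q-1}\le CQ_j(r_j)+Cr_j^Nm_j(r_j)^{q-1}\le CQ_j(r_j).
\]
Thus \eqref{step} applies again and forces $t_j=R_j/16$ for large $j$.
\end{proof}

\begin{corollary}\label{cor:bubble}
Let $u_j$ solve \eqref{eq} in $B_{R_j'}$, with $u_j\le H$ in $B_{R_j}$, where $R_j\le R_j'$ and $R_j\to\infty$. Suppose that $u_j\to U\not\equiv0$ locally uniformly, and that $U$ is radial and nonincreasing about some point. Then $Q_j(R_j)$ is bounded. If also $R_j/R_j'\to0$, then $(R_j)$ is a Green scale.
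\end{corollary}
\begin{proof}
If $Q_j(R_j)\to\infty$, then also $Q_j(R_j/\Lambda_j)\to\infty$ when $\Lambda_j\to\infty$ slowly. So we may assume that $R_j/R_j'\to0$.

The limit $U$ is a bounded entire solution. By its monotonicity, (K1) and Lemma \ref{lem:super}, $U(x)\le Cm_U(|x|)\le C|x|^{-a}$. Lemma \ref{lem:energy} gives $U\in L^q(\RN)$, and so $\omega_U(r)\to0$ as $r\to\infty$. Choose $\rho_i\to\infty$ with $\omega_U(\rho_i)=\min_{[1,\rho_i]}\omega_U$. By Proposition \ref{prop:mass}, $(\rho_i)$ is a Green scale for the constant sequence $U$. Outside $B_{\rho_i}$ we have $UQ_U(\rho_i)\le C\omega_U(\rho_i)^p\le C$. By Proposition \ref{prop:prop}, $Q_U(\rho_i')/Q_U(\rho_i)$ is bounded for every sequence $\rho_i'\ge\rho_i$. Hence $Q_U$ is bounded.

Now let $r_j=\rho_{i(j)}\le R_j$ tend to infinity so slowly that $\frac12\le u_j/U\le2$ in $B_{r_j}$. Then $Q_j(r_j)$ is bounded, and $(r_j)$ is a Green scale for $u_j$ by Proposition \ref{prop:mass}. Proposition \ref{prop:prop} completes the proof.
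\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We begin with Schoen's blow-up procedure. Let $u_j$ solve \eqref{eq} in $B(x_j,2r_j)$, with $r_j^au_j(x_j)\to\infty$. Select $y_j$ and $d_j$ in $B(x_j,r_j)$ with the exponent $\theta=N-\sigma=ap$. By \eqref{select}, $d_j^au_j(y_j)\to\infty$. So a subsequence of the rescalings \eqref{blow} of $u_j$ converges to a bounded entire solution $U$ with $U(0)=1$. We call $U$ a \emph{blow-up limit in} $B(x_j,r_j)$.

\begin{lemma}\label{lem:schoen}
If $u_j(x_j)Q_j(x_j,r_j)\to\infty$, then $r_j^au_j(x_j)\to\infty$, and no blow-up limit in $B(x_j,r_j)$ is radial and nonincreasing about a point.
\end{lemma}
\begin{proof}
The first assertion holds because $m_j(x_j,r_j)\le u_j(x_j)$. Let $R_j=d_ju_j(y_j)^{1/a}$. The rescalings $U_j$ are bounded by $2^\theta$ in $B_{R_j}$, and \eqref{select} gives
\[
Q_{U_j}(R_j)=u_j(y_j)Q_j(y_j,d_j)\ge2^{-\theta}u_j(x_j)Q_j(x_j,r_j)\longrightarrow\infty .
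\]
The second assertion now follows from Corollary \ref{cor:bubble}.
\end{proof}

\begin{proposition}\label{prop:bounded}
Every bounded positive entire solution $u$ lies in $\Ds$ and is radial and strictly decreasing about some point.
\end{proposition}
\begin{proof}
Suppose that $\int u^q=\infty$, and take the annuli of Proposition \ref{prop:annuli}. For each $j$ we translate $u$ so that $\mathbb A_j=\{r_j\le|x|<\rho_j\}$, and we suppress this dependence on $j$. We may assume that $r_j>0$.

For $x\in\mathbb A_j$ we have $B(x,|x|/4)\subset2\mathbb A_j$. By Proposition \ref{prop:annuli}, Lemma \ref{lem:schoen} and (K1), there is $C$ independent of $j$ such that
\begin{equation}\label{annharnack}
u(x)\,Q(|x|)\le C\qquad\text{for all }x\in\mathbb A_j .
\end{equation}
By \eqref{tail}, each dyadic shell in $\mathbb A_j$ therefore has bounded energy.

Split $\mathbb A_j$ into three concentric annuli of equal energy. The ratio of the radii of each of them tends to infinity. By Lemma \ref{lem:energy}, the middle one contains points $x_j$ with $t_j^au(x_j)\to\infty$, where $t_j=|x_j|$. Note that $t_j/r_j\to\infty$ and $\rho_j/t_j\to\infty$. Take a blow-up limit in $B(x_j,t_j/4)$, centred at points $y_j$. By Proposition \ref{prop:annuli}, it is radial and nonincreasing.

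The convergence to this limit gives $\int_{B_{2t_j}}u^{q-1}\ge c/u(y_j)$. By \eqref{tail} and (K1), $Q(r)\ge c/u(y_j)$ for all $r\ge t_j/4$. So \eqref{annharnack} yields
\begin{equation}\label{highest}
u(x)\le Cu(y_j)\qquad\text{for }t_j/4\le|x|<\rho_j .
\end{equation}
In particular this holds in $B(y_j,t_j/2)$. Apply Corollary \ref{cor:bubble} to the rescalings at $y_j$. It shows that $(t_j/2)$, and hence $(4t_j)$, is a Green scale about $y_j$, and that $Q(y_j,4t_j)\le C/u(y_j)$. By \eqref{highest}, Proposition \ref{prop:prop} applies about $y_j$ between the radii $4t_j$ and $\rho_j/2$. It gives $Q(y_j,\rho_j/2)\le C/u(y_j)$. Hence, by \eqref{highest} and \eqref{tail},
\[
\int_{t_j\le|x|<\rho_j}u^q\le Cu(y_j)\int_{B(y_j,2\rho_j)}u^{q-1}\le Cu(y_j)\,Q(y_j,\rho_j/2)\le C .
\]
This is impossible, because the energy of the outermost of the three annuli tends to infinity.

So $u\in L^q(\RN)$. Applying (K5) with cutoffs of large balls gives $u\in\Ds$. By \cite[Theorem 1.1]{LSW2}, every positive solution in $\Ds$ is radial and strictly decreasing about some point.
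\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u\not\equiv0$. By Proposition \ref{prop:bounded}, all blow-up limits are radial and nonincreasing. So Lemma \ref{lem:schoen} gives a constant $C=C(N,s,p)$ such that $u(x)Q(x,r)\le C$ for every solution in $B(x,2r)$. For $x\in B_R$, (K1) gives $m(x,R)\ge m(2R)\ge cm(R)$. Hence $Q(R)\sup_{B_R}u\le C$, which is the first estimate. By \eqref{tail},
\[
\int_{B_R}u^q\le\sup_{B_R}u\int_{B_R}u^{q-1}\le CQ(R)\sup_{B_R}u\le C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Letting $R\to\infty$ in Theorem \ref{thm1}, we get $u\in L^q(\RN)$. By Lemma \ref{lem:harnack}(ii), $u$ is bounded. So (i) follows from Proposition \ref{prop:bounded}.

For (ii), normalize $x_0=0$ and $M=1$. Then $u(x)=m(|x|)$, and Theorem \ref{thm1} gives $u\le C|x|^{-\alpha}$. By Lemma \ref{lem:harnack}(i), $u\ge c$ in $B_1$. For $r\ge1$, \eqref{tail} then gives $Q(r)\ge c\int_{B_1}u^{q-1}\ge c$, that is, $u\ge c|x|^{-\alpha}$ outside $B_1$.

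Finally, let $u_j$ be entire solutions with $u_j(0)=\max u_j=1$. By Lemma \ref{lem:comp}, a subsequence converges locally uniformly to a solution $u$ of the same kind. By (ii) and $\alpha q>N$, the convergence also holds in $L^q(\RN)$. Hence $[u_j]^p=\int u_j^q\to\int u^q=[u]^p$, and uniform convexity gives convergence in $\Ds$.
\end{proof}

\end{document}
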